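\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\bbox}{\hfill\quad\hbox{\vrule width 4pt height 8pt depth 1.5pt}\bigbreak}
\newcommand{\dd}{\hbox{-}}
\newcommand{\cc}{\hbox{-}\cdots\hbox{-}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newtheorem{thm}{}[section]

\title{Holes of consecutive lengths in graphs\\ with bounded clique number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em hole} is an induced cycle with at least four vertices. Scott and Seymour showed that triangle-free graphs of large
chromatic number have holes of many consecutive lengths, and conjectured that this remains true when any fixed clique is excluded.
We prove their conjecture. We also answer two of their questions about sparse sets of hole lengths.
\end{abstract}

\section{Introduction}

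Graphs are finite and simple throughout. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and the clique number of $G$,
and a {\em hole} of $G$ is an induced cycle of length at least four.

Suppose that $\omega(G)$ is bounded and $\chi(G)$ is very large. Which hole lengths must occur? This question goes back to
Gy\'arf\'as~\cite{gyarfas}, whose three conjectures on it are now theorems:
\begin{itemize}
\item $G$ has a hole of odd length (Scott and Seymour~\cite{odd});
\item $G$ has a long hole (Chudnovsky, Scott and Seymour~\cite{long}); and
\item $G$ has a long hole of odd length (Chudnovsky, Scott, Seymour and Spirkl~\cite{longodd}).
\end{itemize}
Scott and Seymour~\cite{residue} later found a common strengthening:

\begin{thm}\label{residue}
For all $\kappa,\ell\ge 1$ there exists $n$ such that every graph $G$ with $\omega(G)\le\kappa$ and $\chi(G)>n$ has holes of all lengths modulo $\ell$.
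\end{thm}

When $\kappa=2$ much more is known, by an earlier theorem of the same authors~\cite{consec}:

\begin{thm}\label{trianglefree}
For each $\nu\ge 1$, every triangle-free graph of sufficiently large chromatic number has holes of $\nu$ consecutive lengths.
\end{thm}

They conjectured in~\cite{consec}, and again in~\cite{residue}, that \ref{trianglefree} holds for every bound on the clique number.
As far as we know, the best result for general $\kappa$ has been that there are long holes of two consecutive lengths~\cite{residue};
that paper also reports an argument for three, which it omits.
The conjecture cannot be reduced to \ref{trianglefree} by passing to an induced subgraph, since there are $K_4$-free graphs of
arbitrarily large chromatic number whose triangle-free induced subgraphs are all $4$-colourable~\cite{chms}.
Our main result is the conjecture in full:

\begin{thm}\label{main}
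For all $\kappa,\nu\ge 1$ there exists $n$ such that if $\omega(G)\le \kappa$ and $\chi(G)>n$, then for some $t$,
$G$ has holes of lengths $t+1,t+2,\ldots,t+\nu$.
\end{thm}

In fact the holes can be chosen so that deleting them and all their neighbours leaves a graph of large chromatic number.
Two sets of vertices (or subgraphs) are {\em anticomplete} if they are disjoint and no edge joins them.
A {\em hole $\nu$-interval} is a set of $\nu$ holes with consecutive lengths. Adapting a term from~\cite{residue}, we call it
{\em $d$-peripheral} if some induced subgraph of chromatic number more than $d$ is anticomplete to all $\nu$ holes.

\begin{thm}\label{peripheral}
For all $\kappa,d\ge 0$ and $\nu\ge 1$ there exists $n$ such that every graph $G$ with $\omega(G)\le\kappa$ and $\chi(G)>n$
has a $d$-peripheral hole $\nu$-interval.
\end{thm}

Repeated application of \ref{peripheral} gives any prescribed number of hole $\nu$-intervals, with holes from different intervals anticomplete.

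Following~\cite{consec}, a set $F$ of positive integers is {\em constricting} if for every $\kappa$, every graph with clique number at most $\kappa$
and sufficiently large chromatic number has a hole with length in $F$. From \ref{main} we obtain at once the following, which is conjecture 1.5 of~\cite{consec}.

\begin{thm}\label{gaps}
Every infinite set of positive integers with bounded gaps is constricting.
\end{thm}

Problems 1.6 and 1.7 of~\cite{consec} ask whether a constricting set can have density zero, and whether its gaps can tend to infinity.
Both answers are yes, and one can say how sparse such a set can be. Here $\log^*$ is the iterated logarithm.

\begin{thm}\label{sparse}
The set of powers of two is constricting. Some constricting set has at most $\log^*n+O(1)$ members in $\{1,\ldots,n\}$,
and every constricting set has at least $\log^*n-O(1)$.
\end{thm}

This is independent of \ref{main} and much easier. It is a short deduction from theorems of K\"uhn and Osthus~\cite{ko} and of
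Liu and Montgomery~\cite{lm}, and it depends on the sets containing the number four. We have not been able to remove that dependence.
In particular we leave the following strengthening of \ref{main} open.

\begin{thm}
{\bf Problem:} Given $\kappa$ and $K$, does every graph with clique number at most $\kappa$ and sufficiently large chromatic number
have holes of all lengths between $t$ and $Kt$, for some $t\ge 4$?
\end{thm}

\section{Balls of bounded radius}

For $X\subseteq V(G)$ we write $\chi(X)$ for $\chi(G[X])$, and we call $X$ {\em connected} if $G[X]$ is connected.
Let $N^{\rho}[v]$ be the set of vertices at distance at most $\rho$ from $v$ in $G$, and let $\chi^{\rho}(G)$ be the largest value of
$\chi(N^{\rho}[v])$, or zero if $G$ is null.

As in~\cite{consec,residue}, the proof divides according to whether large chromatic number is always visible in a ball of bounded radius.
The case when it is was settled by Scott and Seymour; the following is part of theorem 1.10 of~\cite{residue}.
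(Theorem numbers refer to the arXiv versions of the papers cited.)

\begin{thm}\label{controlled}
Let $\rho\ge 3$, $\ell\ge 8\rho^2+6\rho$ and $\kappa\ge 0$ be integers. Let $\mathcal C$ be a class of graphs closed under taking induced subgraphs,
and suppose there is a non-decreasing function $\phi$ with $\chi(G)\le\phi(\chi^{\rho}(G))$ for all $G\in\mathcal C$.
Then there exists $n$ such that every $G\in\mathcal C$ with $\omega(G)\le\kappa$ and $\chi(G)>n$ has a hole of length $\ell$.
\end{thm}

Our work is in the other case. From here to the end of section~\ref{sec:jets}, fix $\nu\ge 1$, and set
$$m=(2\nu+2)(\nu+5),\qquad \rho=6m.$$
For an integer $\tau\ge 1$, a graph $G$ is a {\em $\tau$-candidate} if $\chi^{\rho}(G)\le\tau$, and $\chi(J)\le\tau$ for every induced subgraph $J$ with
$\omega(J)<\omega(G)$. We will prove:

\begin{thm}\label{local}
For all $\tau\ge 1$ and $d\ge 0$ there exists $n$ such that every $\tau$-candidate with chromatic number more than $n$ has a $d$-peripheral hole $\nu$-interval.
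\end{thm}

\noindent{\bf Proof of \ref{peripheral} (and hence of \ref{main}), assuming \ref{local}.}\ \
Fix $d$, and let $\mathcal C_{\kappa}$ be the class of graphs with clique number at most $\kappa$ and no $d$-peripheral hole $\nu$-interval.
This class is closed under taking induced subgraphs. We show by induction on $\kappa$ that its members have bounded chromatic number; this is trivial for $\kappa=0$.
Suppose that all members of $\mathcal C_{\kappa-1}$ are $\tau_0$-colourable, where $\tau_0\ge 1$.

Each $G\in\mathcal C_{\kappa}$ is a $\tau$-candidate for $\tau=\max(\tau_0,\chi^{\rho}(G))$. So by \ref{local}, $\mathcal C_{\kappa}$ satisfies the hypothesis of \ref{controlled}.
Let $\ell=8\rho^2+6\rho$. If $G\in\mathcal C_{\kappa}$ has large enough chromatic number, it therefore has holes of lengths $\ell+1,\ldots,\ell+\nu$.
Together these have at most $\nu(\ell+\nu)$ vertices, and $\chi(N^1[v])\le\tau_0+1$ for every vertex $v$.
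Since this hole $\nu$-interval is not $d$-peripheral, $\chi(G)\le d+\nu(\ell+\nu)(\tau_0+1)$. The induction is complete.~\bbox

The proof of \ref{local} occupies sections \ref{sec:gradings}--\ref{sec:jets}. It does not use \ref{trianglefree}.

\section{Gradings}\label{sec:gradings}

Let $G$ be a $\tau$-candidate. A {\em grading} of a set $C\subseteq V(G)$ is a function $f:C\to\mathbb Z$ such that each {\em class} $f^{-1}(i)$ has
chromatic number at most $\tau$. We say $v$ is {\em later} than $u$ if $f(v)>f(u)$.
We need two lemmas of Chudnovsky, Scott, Seymour and Spirkl. The first is theorem 2.2 of~\cite{longodd}, applied to $G[C]$.

\begin{thm}\label{touch}
Let $f$ be a grading of a set $C$ in a $\tau$-candidate $G$, let $c\ge 0$, and let $H$ be a subgraph of $G[C]$, not necessarily induced, with $\chi(H)>2c+3\tau$.
Then there are an edge $uv$ of $H$ and a connected set $X\subseteq C$ such that
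\begin{itemize}
\item $\chi(X)>c$;
\item every vertex of $X$ is later than both $u$ and $v$; and
\item exactly one of $u,v$ has a neighbour (in $G$) in $X$.
\end{itemize}
\end{thm}

The second is a variant of theorem 2.4 of~\cite{longodd}, with the same proof. It is the only step in the proof of \ref{local} that involves cliques.

\begin{thm}\label{square}
Let $f$ be a grading of a set $C$ in a $\tau$-candidate $G$. For each $v\in C$ let $b(v)\notin C$ be a neighbour of $v$, such that
$b(u)$ is nonadjacent to $v$ whenever $f(u)<f(v)$. Call an edge $uv$ of $G[C]$ {\em square} if $f(u)\ne f(v)$, and $b(u)$ is nonadjacent to $v$, and $b(v)$ is nonadjacent to $u$.
Then every subset of $C$ with chromatic number more than $\tau^2$ contains both ends of a square edge.
Hence the graph on $C$ formed by the square edges has chromatic number at least $\chi(C)/\tau^2$.
\end{thm}
\Proof
Partition the given subset into $\tau$ sets, each meeting every class in a stable set. One of them has chromatic number more than $\tau$,
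and so includes a clique $K$ with $|K|=\omega(G)$. The vertices of $K$ lie in different classes; let $v$ be the latest.
Since $K$ is a maximum clique, some $u\in K$ is nonadjacent to $b(v)$, and then $uv$ is square.~\bbox

\section{Showers and detours}

Showers, jets and recirculators were introduced in~\cite{consec}. We number the levels from the bottom, in the opposite order to that paper.
A {\em shower} in $G$ is a sequence $\mathcal S=(L_0,\ldots,L_k,s)$, where $k\ge 1$ and $L_0,\ldots,L_k$ are disjoint subsets of $V(G)$, such that
\begin{itemize}
\item $L_0$ is connected, $s\in L_0$, and $|L_k|=1$;
\item for $1\le i<k$, each vertex of $L_i$ has a neighbour in $L_{i+1}$; and
\item there are no edges between $L_i$ and $L_j$ when $|i-j|\ge 2$.
\end{itemize}
Let $V(\mathcal S)=L_0\cup\cdots\cup L_k$. The vertices of $L_i$ have {\em height} $i$, the vertex in $L_k$ is the {\em head}, and $s$ is the {\em drain}.
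The {\em floor} is the set of vertices of $L_0$ with a neighbour in $L_1$. A {\em tower} of a floor vertex $v$ is a path $v_0\dd v_1\cc v_k$ with $v_0=v$ and
$v_i\in L_i$ for each $i$. Every floor vertex has a tower. In particular, if $G$ is a $\tau$-candidate and the floor has chromatic number more than $\tau$, then $k>\rho$.

A {\em jet} is an induced path of $G[V(\mathcal S)]$ from the drain to the head. A {\em recirculator} is an induced path of $G$ from the drain to the head
whose internal vertices lie outside $V(\mathcal S)$ and have no neighbours in $V(\mathcal S)$ other than the drain and the head.
Theorems 5.2 and 5.3 of~\cite{consec}, which do not assume that $G$ is triangle-free, give:

\begin{thm}\label{getshower}
Let $c,\tau\ge 0$. If $\chi^8(G)\le\tau$ and $\chi(G)>44c+4\tau$, then there is a shower in $G$ that has a recirculator and whose floor has chromatic number more than $c$.
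\end{thm}

So we are looking for jets of consecutive lengths. Say a shower is {\em $(j,d)$-complete} if it has $j$ jets with consecutive lengths,
and some subset of its floor with chromatic number more than $d$ is anticomplete to all of them.

One way to obtain such jets is to join in series several pairs of paths whose lengths differ by one. Similar chains are used in~\cite{residue},
where lengths matter only modulo a fixed number, and in~\cite{lm}.
A {\em detour} in $\mathcal S$ is a triple $(P_1,P_2,X)$ such that
\begin{itemize}
\item $P_1,P_2$ are induced paths of $G[V(\mathcal S)]$, both from $s$ to the same vertex $u\in L_0$, with lengths differing by one;
\item $X$ is a connected subset of the floor, $u\notin X$, and $u$ has a neighbour in $X$; and
\item $X$ is anticomplete to $V(P_1\cup P_2)\setminus\{u\}$.
\end{itemize}
Its {\em value} is the chromatic number of the set of vertices in $X$ that have a tower anticomplete to $P_1\cup P_2$.
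The heart of the paper is that when there is no detour of large value, all the jets we need can be found at once:

\begin{thm}\label{key}
For all $\tau\ge 1$ and $c\ge 0$ there exists $n$ such that every shower in a $\tau$-candidate whose floor has chromatic number more than $n$
either has a detour of value more than $c$, or is $(\nu,c)$-complete.
\end{thm}

\noindent{\bf Proof of \ref{local}, assuming \ref{key}.}\ \
We show that for $1\le j\le\nu$ there exists $n_j$ such that every shower $\mathcal S$ in a $\tau$-candidate, with floor of chromatic number more than $n_j$, is $(j,d)$-complete.

Take $n_1=2(d+\tau)$. Let $J$ be a shortest jet. Classify the floor vertices by their distance from $s$ in $G[V(\mathcal S)]$.
Since adjacent vertices have distances differing by at most one, there exists $r\ge 1$ such that the set $Y$ of floor vertices at distance $r$ has $\chi(Y)>d+\tau$.
A vertex of $J$ that lies in $Y$ or has a neighbour in $Y$ is at distance $r-1$, $r$ or $r+1$ from $s$ along $J$. So by deleting one ball of radius three from $Y$ we obtain a set anticomplete to $J$,
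and it has chromatic number more than $d$.

Now let $j<\nu$, and let $n_{j+1}$ be given by \ref{key} with $c=\max(n_j,d)$. We may assume that $\mathcal S$ has a detour $(P_1,P_2,X)$ of value more than $n_j$.
Let $u$ be as in the definition of a detour. For each $x\in X$ that has a tower anticomplete to $P_1\cup P_2$, choose one, and for $i\ge 1$ let $L_i'$ be the set of
vertices of height $i$ in the chosen towers. Then $\mathcal S'=(X\cup\{u\},L_1',\ldots,L_k',u)$ is a shower with floor of chromatic number more than $n_j$.
Hence it has jets $J_1,\ldots,J_j$ of consecutive lengths, and there is a set $Y\subseteq X$ with $\chi(Y)>d$ anticomplete to them all.
Since $V(P_1\cup P_2)\setminus\{u\}$ is anticomplete to $V(\mathcal S')\setminus\{u\}$, each union $P_a\cup J_b$ is a jet of $\mathcal S$, and is anticomplete to $Y$.
These jets have $j+1$ consecutive lengths. Thus $n_1,\ldots,n_{\nu}$ exist.

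Finally, by \ref{getshower}, a $\tau$-candidate with large enough chromatic number contains a shower with a recirculator and with floor of chromatic number
more than $\max(n_{\nu},\tau)$. This shower is $(\nu,d)$-complete, and adding the recirculator to each of the $\nu$ jets gives a $d$-peripheral hole $\nu$-interval.~\bbox

Here is the plan for \ref{key}. Run a breadth-first search from the drain, using only vertices of height less than $p$.
An edge between two floor vertices at the same distance should give a detour, and essentially the only obstacle is that the search may touch the towers of the floor vertices
at height $p$, long before it reaches their feet. But then we can use such a contact to enter a tower from above, and start a second search there, this time allowing at height $p-1$
only vertices of the towers we are interested in. The second search must meet the same obstacle. It follows that two of our towers
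are joined at height exactly $p$, and are far apart below it. This happens for every $p$ from $3$ to $m$, and in every part of the floor with large chromatic number.
So a jet can climb one tower to height $p$, descend another, and step across to a third, which it follows to the head. Increasing $p$ by one adds two to the length,
and a small change near the start of the jet supplies the other parity.

\section{Feeds}\label{sec:feeds}

In this section and the next two, $\tau\ge 1$ and $c\ge 0$ are integers, $G$ is a $\tau$-candidate, and $\mathcal S=(L_0,\ldots,L_k,s)$ is a shower in $G$ with $k>m$
and {\em with no detour of value more than $c$}. We denote its floor by $M$, and put
$$\alpha=2\tau^2(2c+7\tau),\qquad \beta=5\alpha+10\tau.$$
We also suppose that one tower $v_0\cc v_k$ has been selected for each $v\in M$, and call it {\em the} tower of $v$.
Until section~\ref{sec:straight} the selection is arbitrary. The next lemma will be applied to both of the searches just described.

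\begin{thm}\label{search}
Let $1\le p\le m$ and $D\subseteq M$. Let $Q$ be an induced path of $G[V(\mathcal S)]$ from $s$ to a vertex $q$ (possibly $q=s$), and let $Z\subseteq V(\mathcal S)$
be a connected set containing $q$, such that
\begin{itemize}
\item $q$ has height at most $p$, and all other vertices of $Z$ have height less than $p$;
\item $v_0,\ldots,v_{p-1}\in Z$ for each $v\in D$; and
\item $Q\setminus q$ is anticomplete to $Z\setminus\{q\}$, and to the tower of each $v\in D$.
\end{itemize}
For $z\in Z$ let $\delta(z)$ be the distance from $q$ to $z$ in $G[Z]$. Let $T$ be the set of $v\in D$ such that $v_p$ has no neighbour $z\in Z$ with
$\delta(z)\le\delta(v)-4m$. Then $\chi(T)\le\alpha$.
\end{thm}
\Proof
Suppose that $\chi(T)>\alpha$. Then for some $r\ge 1$ the set $C=\{v\in T:\delta(v)=r\}$ has $\chi(C)>\alpha/2$.
Enumerate the vertices $z\in Z$ with $\delta(z)=r-1$. For $v\in C$ let $b(v)$ be the first of them adjacent to $v$, and let $f(v)$ be its position in the enumeration.
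Then $f$ is a grading of $C$, and by \ref{square} the square edges form a graph with chromatic number more than $2(c+2\tau)+3\tau$.
By \ref{touch} there are a square edge $uv$ and a connected set $X\subseteq C$ with $\chi(X)>c+2\tau$, consisting of vertices later than $u$ and $v$,
such that $u$ has a neighbour in $X$ and $v$ does not.

Let $P_1$ consist of $Q$, a shortest path of $G[Z]$ from $q$ to $b(u)$, and the edge $b(u)u$.
Let $P_2$ consist of $Q$, a shortest path of $G[Z]$ from $q$ to $b(v)$, and the path $b(v)\dd v\dd u$.
Both are induced paths (the second because $uv$ is square), and $P_2$ is one edge longer than $P_1$.
The vertices $b(u),b(v)$ have no neighbours in $X$, by the definition of $f$; nor does $v$, nor any vertex of $Q\setminus q$, nor any $z\in Z$ with $\delta(z)\le r-2$.
So $(P_1,P_2,X)$ is a detour.

Let $x\in X\setminus(N^{\rho}[q]\cup N^{\rho}[u])$, and suppose that a vertex $x_i$ of its tower is equal or adjacent to some $w\in V(P_1\cup P_2)$.
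By the third hypothesis $w\in Z$. Hence $i\le p+1$, and $w$ is at distance at most $m+2$ from $x$. Consequently $w\ne q$, and $w$ is at distance more than $4m$ from $u$.
It follows that $w$ has height less than $p$, and $\delta(w)\le r-4m$. Thus $i\le p$; and $i\ne p$, since $x\in T$.
But then $x_i\in Z$ and $\delta(x_i)\ge r-i>\delta(w)+1$, which is impossible.

So the detour has value at least $\chi(X)-2\tau>c$, contrary to our assumption on $\mathcal S$.~\bbox

For $1\le p\le m$, let $Z_p$ be the vertex set of the component of $G[L_0\cup\cdots\cup L_{p-1}]$ that includes $L_0$,
and let $\delta_p(z)$ be the distance from $s$ to $z$ in $G[Z_p]$. Fix an enumeration of $Z_p$ in which $\delta_p$ is non-decreasing.
If $x\in L_p$ has a neighbour in $Z_p$, let $\iota_p(x)$ be the position of its first neighbour $y$ in this enumeration.
Choose a shortest path of $G[Z_p]$ from $s$ to $y$, and add the edge $yx$. We call the resulting path the {\em feed} of $x$, and denote it by $Q(x)$.
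The vertices of $Q(x)\setminus x$ other than $y$ all precede $y$ in the enumeration, so $Q(x)$ is induced.
None of this depends on the selection of towers.

For $v\in M$ define $f_p(v)=\iota_p(v_p)$. Each class of $f_p$ lies in a ball of radius $p+1$, so $f_p$ is a grading of $M$.
A set $D\subseteq M$ is {\em $p$-fed}, with {\em depth} $r$, if for each $v\in D$ we have $\delta_p(v)=r$, and $\delta_p(y)\le r-4m$ for every vertex $y$ of $Q(v_p)\setminus v_p$.
Subsets of $p$-fed sets are $p$-fed.

\begin{thm}\label{fed}
Let $1\le p\le m$.
\begin{itemize}
\item Every set $C\subseteq M$ has a $p$-fed subset with chromatic number at least $(\chi(C)-\alpha)/2$.
\item If $D$ is $p$-fed and $u,v\in D$ (possibly equal), then $Q(u_p)\setminus u_p$ is anticomplete to $\{v_0,\ldots,v_{p-1}\}$.
If also $f_p(u)<f_p(v)$, it is anticomplete to the whole tower of $v$.
\end{itemize}
\end{thm}
\Proof
Apply \ref{search} to the set $C$, with $q=s$ and $Z=Z_p$, and let $T$ be as defined there. For some $r$, the set of $v\in C\setminus T$ with $\delta_p(v)=r$ has chromatic number at least $(\chi(C)-\alpha)/2$,
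and it is $p$-fed.

For the second statement, let $D$ have depth $r$. For $i<p$ we have $\delta_p(v_i)>r-m$, while $\delta_p\le r-4m$ on $Q(u_p)\setminus u_p$.
For $i>p$, $v_i$ has no neighbour in $Z_p$. And if $f_p(u)<f_p(v)$, then every vertex of $Q(u_p)\setminus u_p$ precedes the first neighbour of $v_p$.~\bbox

\section{Links}

Let $3\le p\le m$. Two vertices $u,z\in M$ are {\em $p$-linked} if
\begin{itemize}
\item[(L1)] one of $u_p,z_p$ is adjacent to both $u_{p-1}$ and $z_{p-1}$;
\item[(L2)] $\{u_0,\ldots,u_{p-1}\}$ is anticomplete to $\{z_0,\ldots,z_{p-1}\}$; and
\item[(L3)] no path of $G[L_0\cup\cdots\cup L_{p-2}]$ between $u$ and $z$ has length at most $3m$.
\end{itemize}
This relation is symmetric. The second search shows that linked pairs are everywhere.

\begin{thm}\label{links}
Let $3\le p\le m$. Every subset of $M$ with chromatic number more than $\beta$ contains two $p$-linked vertices.
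\end{thm}
\Proof
By \ref{fed}, the given set has a $p$-fed subset $D$, of depth $r$ say, with $\chi(D)>2(\alpha+\tau)+3\tau$.
Apply \ref{touch} to the grading $f_p$ and the graph $G[D]$. We obtain a vertex $w\in D$ and a connected set $X\subseteq D$ with $\chi(X)>\alpha+\tau$,
such that $w$ has a neighbour in $X$ and every vertex of $X$ is later than $w$.
Let $q=w_p$, and let $W$ consist of
\begin{itemize}
\item the vertex $q$;
\item the vertices $x_{p-1}$ for $x\in X\cup\{w\}$; and
\item all vertices $y\in Z_p$ of height at most $p-2$ with $\delta_p(y)\ge r-3m$.
\end{itemize}
Then $x_0,\ldots,x_{p-1}\in W$ for each $x\in X\cup\{w\}$. Since $X\cup\{w\}$ is connected, all these vertices lie in the same component of $G[W]$ as $q$;
let $Z$ be its vertex set. Every vertex of $W\setminus\{q\}$ belongs to $Z_p$ and has $\delta_p\ge r-3m$, so $Q(q)\setminus q$ is anticomplete to $Z\setminus\{q\}$.
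By \ref{fed} it is also anticomplete to the tower of each vertex of $X$.

Thus \ref{search} applies to $X$, $Q(q)$ and $Z$; let $T$ be as defined there. Since $\chi(X)>\alpha+\tau$, there exists $z\in X\setminus(T\cup N^{\rho}[q])$.
As $z\notin T$, the vertex $z_p$ has a neighbour $y\in Z$ whose distance from $z$ in $G[W]$ is at least $4m$.
As $z\notin N^{\rho}[q]$, we have $y\ne q$. So $y$ has height $p-1$, and therefore $y=u_{p-1}$ for some $u\in X\cup\{w\}$.

We claim that $u,z$ are $p$-linked. Certainly (L1) holds. If (L2) failed, $G[W]$ would contain a path from $y$ to $z$ of length at most $2p-1$.
If (L3) failed, the offending path would lie in $G[W]$, since $\delta_p(u)=r$; and so $G[W]$ would contain a path from $y$ to $z$ of length at most $p-1+3m$.
Both bounds are less than $4m$, and the claim follows.~\bbox

\section{Straightening the towers}\label{sec:straight}

Next we need some control over the edges between different towers. From now on, we select the tower of each $v\in M$ so that $\iota_m(v_m)$ is as small as possible,
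and we write $f$ for $f_m$.

\begin{thm}\label{leftmost}
Let $u,v\in M$ with $f(u)<f(v)$. Then $u_i\ne v_i$ for $0\le i\le m$, and $u_{i+1}$ is nonadjacent to $v_i$ for $0\le i<m$.
\end{thm}
\Proof
Otherwise $v$ would have a tower containing $u_m$, contrary to the selection of its tower.~\bbox

An edge $uv$ of $G[M]$ is {\em straight} if $f(u)\ne f(v)$, and every edge between the (disjoint) sets $\{u_0,\ldots,u_m\}$ and $\{v_0,\ldots,v_m\}$ joins two vertices of the same height.

\begin{thm}\label{straight}
There exists $C\subseteq M$ with $\chi(C)\ge(\chi(M)-\alpha)/(4c+10\tau)$, such that every subset of $C$ with chromatic number more than $\tau^2$ contains both ends of a straight edge.
\end{thm}
\Proof
By \ref{fed} there is an $m$-fed set $D$ with $\chi(D)\ge(\chi(M)-\alpha)/2$. By \ref{leftmost}, we may apply \ref{square} to $D$ and $f$, with $b(v)=v_1$.
Let $H$ be the graph on $D$ formed by the edges that are square but not straight. It suffices to show that $\chi(H)\le 2c+5\tau$,
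since then we may take $C$ to be the colour class, in an optimal colouring of $H$, that has the largest chromatic number in $G$.

Suppose that $\chi(H)>2c+5\tau$. By \ref{touch} there are an edge $uv$ of $H$, with $f(u)<f(v)$ say, and a connected set $X\subseteq D$ with $\chi(X)>c+\tau$,
consisting of vertices later than $v$, such that exactly one of $u,v$ has a neighbour in $X$.
Since $uv$ is not straight, \ref{leftmost} implies that $v_{i+1}$ is adjacent to $u_i$ for some $i<m$; and $i\ge 1$ since $uv$ is square.
Let $A$ and $B$ be obtained from the feed $Q(v_m)$ by appending
$$v_m\cc v_{i+1}\dd u_i\cc u_0\qquad\mbox{and}\qquad v_m\cc v_{i+1}\dd v_i\cc v_0$$
respectively. By \ref{fed} these are induced paths, and they have the same length. Since $uv$ is square, each of them remains induced when we extend it by the edge $uv$.

If $u$ has a neighbour in $X$, let $P_1=A$ and let $P_2$ be the extension of $B$. Otherwise let $P_1=B$ and let $P_2$ be the extension of $A$.
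By \ref{fed}, $Q(v_m)\setminus v_m$ is anticomplete to the tower of every vertex of $X$; and by \ref{leftmost}, $u_1,v_1$ have no neighbours in $X$.
So $(P_1,P_2,X)$ is a detour. Each vertex of $P_1\cup P_2$ not in $Q(v_m)\setminus v_m$ has height at most $m$ and is at distance at most $m$ from $v$.
Hence the tower of every vertex in $X\setminus N^{\rho}[v]$ is anticomplete to $P_1\cup P_2$, and the detour has value at least $\chi(X)-\tau>c$, a contradiction.~\bbox

That deals with the towers of adjacent vertices. For other pairs we use the fact that an edge between two towers gives a second route to the head,
longer by one or by two. This idea is adapted from~\cite{consec}, where it appears in the stabilization of showers and in the notion of a switch.

For $v\in M$ and $0\le i\le m$, let $E_i(v)$ be the set of all $e\in\{0,1,\ldots,2\nu\}$ such that there is an induced path of length $k-i+e$ from the head to $v_i$,
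all of whose vertices except $v_i$ lie in $L_{i+1}\cup\cdots\cup L_k$. Then $0\in E_i(v)$; and $E_{i+1}(v)\subseteq E_i(v)$ for $i<m$, since we can append the edge $v_{i+1}v_i$.

\begin{thm}\label{window}
For every $C\subseteq M$ there exist $C'\subseteq C$ with $\chi(C')\ge\chi(C)/((2\nu+1)4^{\nu})$, and an integer $h$ with $2\le h\le m-\nu-5$, such that either
\begin{itemize}
\item[{\rm(a)}] $\{0,2,4,\ldots,2\nu\}\subseteq E_h(v)$ for all $v\in C'$; or
\item[{\rm(b)}] for all $u,v\in C'$ with $f(u)\ne f(v)$, the sets $\{u_{h+1},\ldots,u_{h+\nu+4}\}$ and $\{v_{h+1},\ldots,v_{h+\nu+4}\}$ are anticomplete.
\end{itemize}
\end{thm}
\Proof
Let $\mu=\nu+5$. For $v\in C$, the $2\nu+2$ sets $E_{\mu}(v)\supseteq E_{2\mu}(v)\supseteq\cdots\supseteq E_{m}(v)$ have sizes between $1$ and $2\nu+1$,
so two consecutive ones are equal. Thus there exist $h\in\{\mu,2\mu,\ldots,m-\mu\}$ and a set $E$ such that $E_i(v)=E$ for $h\le i\le h+\mu$.
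There are at most $(2\nu+1)4^{\nu}$ possible pairs $(h,E)$, so we can choose $C'$, with chromatic number as stated, such that the same pair serves for all $v\in C'$.

Suppose that (b) fails for $u,v\in C'$, where $f(u)<f(v)$. By \ref{leftmost}, the two sets in (b) are disjoint, and each edge between them has the form $u_iv_i$ or $u_iv_{i+1}$.
Let $e\in E$.

Assume first that there is an edge $u_iv_i$ with $h<i<h+\mu$. Take a path witnessing that $e\in E_{i+1}(u)$, and append $u_{i+1}\dd u_i\dd v_i\dd v_{i-1}$.
The only possible chords are $u_{i+1}v_i$ and $u_iv_{i-1}$, and \ref{leftmost} excludes them. So $e+1\in E_{i-1}(v)=E$, provided that $e+1\le 2\nu$.

If there is no such edge, then there is an edge $u_iv_{i+1}$ with $h<i<h+\mu-1$. Take a path witnessing that $e\in E_{i+2}(u)$, and append
$$u_{i+2}\dd u_{i+1}\dd u_i\dd v_{i+1}\dd v_i\dd v_{i-1}.$$
The possible chords are $u_{i+1}v_{i+1}$ and $u_iv_i$, which are absent by assumption, and $u_{i+2}v_{i+1}$, $u_{i+1}v_i$ and $u_iv_{i-1}$, which are excluded by \ref{leftmost}.
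So $e+2\in E_{i-1}(v)=E$, provided that $e+2\le 2\nu$.

In either case, since $0\in E$, it follows that (a) holds.~\bbox

\section{Consecutive jets}\label{sec:jets}

We are ready to prove \ref{key}. For convenience, here it is again.

\begin{thm}\label{key2}
For all $\tau\ge 1$ and $c\ge 0$ there exists $n$ such that every shower in a $\tau$-candidate whose floor has chromatic number more than $n$
either has a detour of value more than $c$, or is $(\nu,c)$-complete.
\end{thm}
\Proof
Let $\mathcal S=(L_0,\ldots,L_k,s)$ be a shower in a $\tau$-candidate $G$, with no detour of value more than $c$, and with floor $M$, where $\chi(M)>n\ge\tau$.
Then $k>m$, and the last three sections apply. We select the towers as in section~\ref{sec:straight}, and use two gradings, $f=f_m$ and $g=f_1$.

Take $C$ as in \ref{straight}, and then $C'$ and $h$ as in \ref{window}. Pass to a $1$-fed subset of $C'$ by \ref{fed}; and then, losing a factor of at most $\tau$
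in chromatic number, pass to a subset $D$ meeting each class of $g$ in a stable set. The loss at each step depends only on $\nu,\tau$ and $c$. So we can choose $n$ to ensure that
$$\chi(D)>c+\tau^2+m\left(\tau^2+(\nu+1)\beta\right).$$
Call $(v,u)$ a {\em step} if $v,u\in D$, the edge $vu$ exists and is straight, and $g(v)<g(u)$. Every subset of $D$ with chromatic number more than $\tau^2$ contains both vertices of a step.

Given a step $(v,u)$, we define two paths starting from $s$. Let $A_v$ be the feed $Q(v_1)$ followed by $v_1\cc v_m$. Let $A_u$ be $Q(v_1)$ followed by
$$v_1\dd u_1\dd u_2\cc u_m\qquad\mbox{or}\qquad v_1\dd v_0\dd u_0\dd u_1\dd u_2\cc u_m,$$
according as $v_1,u_1$ are adjacent or not. Both paths are induced, by \ref{fed} and because $vu$ is straight.
Writing $a_v,a_u$ for their lengths, we have $a_u-a_v\in\{1,3\}$.

\bigskip
\noindent(1) {\em It suffices to find a step $(v,u)$ and an integer $\lambda$ such that, for each $w\in\{v,u\}$ and $0\le j\le\nu$, there is a jet of length $a_w+\lambda+2j$
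whose vertices of height at most one all belong to $V(Q(v_1))\cup N^{3m}[v]$.}

\bigskip
Since $a_u-a_v\in\{1,3\}$, the lengths of these jets include all integers from $a_v+\lambda+2$ to $a_v+\lambda+2\nu+1$.
By \ref{fed}, $D$ is anticomplete to $Q(v_1)\setminus v_1$. Hence $D\setminus N^{\rho}[v]$ is anticomplete to all these jets, and it has chromatic number more than $c$.
So $\mathcal S$ is $(\nu,c)$-complete, which gives (1).

\bigskip
Suppose that outcome (a) of \ref{window} holds. Take any step $(v,u)$. For $w\in\{v,u\}$ and $0\le j\le\nu$, follow $A_w$ from $s$ to $w_h$, and continue to the head along a path witnessing that
$2j\in E_h(w)$. Apart from $w_h$, the first part lies below height $h$ and the second lies above it, so this is a jet. Its length is $a_w+k-m+2j$, and (1) applies.
We may therefore assume that outcome (b) holds.

\bigskip
\noindent(2) {\em There exist a step $(v,u)$ and an integer $t$ with $0\le t\le h$, with the following property. For each $w\in\{v,u\}$ and each $p$ with $h+3\le p\le h+\nu+3$,
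there is a step $(z,z')$ such that
\begin{itemize}
\item $w,z$ are $p$-linked, and $g(w)<g(z)$; and
\item $t$ is the largest $i\le h$ such that $z_i,z_i'$ are adjacent.
\end{itemize}}

The set of vertices in $D$ that are not the first vertex of any step has chromatic number at most $\tau^2$. For every other $z\in D$ choose a step $(z,z')$,
and record the largest $i\le h$ such that $z_i,z_i'$ are adjacent. There are $h+1\le m$ possible values. Hence there exist $t$ and a set $D_1\subseteq D$ with
$\chi(D_1)>\tau^2+(\nu+1)\beta$, such that the value recorded is $t$ for all $z\in D_1$.

Let $h+3\le p\le h+\nu+3$. If $w,z$ are $p$-linked then $g(w)\ne g(z)$, since otherwise $w_1,z_1$ would have a common neighbour in $L_0$, contrary to (L3).
So the set of $w\in D_1$ that are not $p$-linked to any $z\in D_1$ with $g(z)>g(w)$ contains no $p$-linked pair. By \ref{links}, it has chromatic number at most $\beta$.
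Delete these $\nu+1$ sets from $D_1$. What remains has chromatic number more than $\tau^2$, and so contains a step $(v,u)$; and this step satisfies (2).

\bigskip
Fix $(v,u)$ and $t$ as in (2). Let $w\in\{v,u\}$, let $p=h+3+j$ where $0\le j\le\nu$, and let $(z,z')$ be the corresponding step.
By (L1), some $x\in\{w_p,z_p\}$ is adjacent to both $w_{p-1}$ and $z_{p-1}$. Let $J$ be the walk that follows $A_w$ from $s$ to $w_{p-1}$, and continues along
$$w_{p-1}\dd x\dd z_{p-1}\dd z_{p-2}\cc z_t\dd z_t'\dd z_{t+1}'\cc z_k'.$$

\noindent(3) {\em $J$ is a jet.}

\bigskip
The towers of $w$ and $z$ are joined by an edge between heights $p-1$ and $p$, so $f(w)=f(z)$ by (b). Since $zz'$ is straight, $f(z')$ is different from this common value.
By (b) again, and since $p+1\le h+\nu+4$,
$$\{z_{h+1}',\ldots,z_{p+1}'\}\mbox{ is anticomplete to }\{w_{h+1},\ldots,w_p\}\cup\{z_{h+1},\ldots,z_p\}.\eqno(*)$$
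Divide $J$ into five consecutive induced paths:
\begin{itemize}
\item $Q=Q(v_1)\setminus v_1$;
\item the subpath $A$ of $A_w$ from $v_1$ to $w_{p-1}$, whose vertices are among $v_0,v_1,w_0,\ldots,w_{p-1}$;
\item the vertex $x$;
\item $B=z_{p-1}\cc z_t$; and
\item $B'=z_t'\cc z_k'$.
\end{itemize}
We must check that these are disjoint, and that all edges between them are edges of $J$.

The union of $Q$ and $A$, with the edge of $J$ joining them, is a subpath of the induced path $A_w$. Since $g(v)\le g(w)<g(z)<g(z')$, \ref{fed} shows that $Q$ is anticomplete to $B$ and to $B'$;
and $Q$ is anticomplete to $x$, since $V(Q)\subseteq L_0$.

The vertex $x$ has height $p$. So it is not in $A\cup B$, and its only neighbours there are $w_{p-1}$ and $z_{p-1}$. By $(*)$ it is anticomplete to $B'$.

Since $zz'$ is straight, $B$ and $B'$ are disjoint, and every edge between them has the form $z_iz_i'$ with $t\le i<p$. There is no such edge with $t<i\le h$, by (2),
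and none with $h<i<p$, by $(*)$.

Finally, suppose that $a\in V(A)$ is equal or adjacent to $b\in V(B\cup B')$. If both have height more than $h$, then $a\in\{w_{h+1},\ldots,w_{p-1}\}$, and we contradict (L2) or $(*)$.
So both have height at most $h+1\le p-2$. In $G[L_0\cup\cdots\cup L_{p-2}]$ there is then a path from $w$ to $a$ of length at most $h+1$, and a path from $b$ to $z$ of length at most $h+2$.
Since $2h+4\le 3m$, this contradicts (L3). Thus (3) holds.

\bigskip
The length of $J$ is
$$\bigl(a_w-(m-p+1)\bigr)+2+(p-1-t)+1+(k-t)=a_w+\lambda+2j,$$
where $\lambda=k-m+2h-2t+7$ depends on neither $w$ nor $j$. Every vertex of $J$ of height at most one that is not in $Q(v_1)$ is at distance at most $2p+3\le 3m$ from $v$.
So (1) applies. This completes the proof of \ref{key2}, and with it the proofs of \ref{local}, \ref{peripheral} and \ref{main}.~\bbox

\section{Sparse constricting sets}

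It remains to prove \ref{sparse}. The {\em $1$-subdivision} of a graph is obtained by replacing each of its edges with a path of length two.
We use the following theorem of K\"uhn and Osthus~\cite{ko}.

\begin{thm}\label{ko}
For all $a,s\ge 1$ there exists $d$ such that every graph with average degree at least $d$ and with no $K_{s,s}$ subgraph
has an induced subgraph that is the $1$-subdivision of a graph with average degree at least $a$.
\end{thm}

We also use corollary 1.3 of Liu and Montgomery~\cite{lm}:

\begin{thm}\label{lm}
Let $\sigma_1<\sigma_2<\cdots$ be positive even integers with $\sigma_{i+1}\le\exp(\sigma_i^{1/10})$ for all $i$.
Then there exists $a$ such that every graph with average degree at least $a$ has a cycle of length $\sigma_i$ for some $i$.
\end{thm}

Together they yield:

\begin{thm}\label{four}
If $\sigma_1,\sigma_2,\ldots$ are as in \ref{lm}, then $\{4,2\sigma_1,2\sigma_2,\ldots\}$ is constricting.
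\end{thm}
\Proof
Let $a$ be as in \ref{lm}. Suppose that $\omega(G)\le\kappa$ and $G$ has no hole of length four. Then $G$ has no $K_{\kappa+1,\kappa+1}$ subgraph,
because each side of such a subgraph would contain two nonadjacent vertices. Some induced subgraph of $G$ has minimum degree at least $\chi(G)-1$.
So if $\chi(G)$ is large enough, \ref{ko} provides an induced subgraph of $G$ that is the $1$-subdivision of a graph $H$ with average degree at least $a$.
Now $H$ has a cycle of length $\sigma_i$ for some $i$, and its $1$-subdivision is a hole of $G$ of length $2\sigma_i$.~\bbox

\noindent{\bf Proof of \ref{sparse}.}\ \
For the first assertion, apply \ref{four} to the sequence of all sufficiently large powers of two.

For the second, let $\sigma_1\ge 21^{20}$ be even, and let $\sigma_{i+1}$ be the largest even integer not exceeding $\exp(\sigma_i^{1/10})$.
The numbers $y_i=\sigma_i^{1/20}$ satisfy $y_{i+1}\ge e^{y_i}$. So the set given by \ref{four} has at most $\log^*n+O(1)$ members in $\{1,\ldots,n\}$.

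For the third, let $F$ be constricting, and choose $c$ such that every triangle-free graph with chromatic number more than $c$ has a hole with length in $F$.
By the random construction of Erd\H{o}s~\cite{erdos}, there is a constant $a\ge 1$ such that for every $g\ge 3$, some graph with at most $e^{ag}$ vertices has
girth more than $g$ and chromatic number more than $c$. (Take a random graph whose expected average degree is a large constant, and delete a vertex from each short cycle.)
Hence for every $g\ge 3$ there exists $g'\in F$ with $g<g'\le e^{ag}$, and so with $2ag'\le e^{2ag}$.
Iterating this gives at least $\log^*n-O(1)$ members of $F$ in $\{1,\ldots,n\}$.~\bbox

\begin{thebibliography}{99}

\bibitem{chms} A. Carbonero, P. Hompe, B. Moore and S. Spirkl, ``A counterexample to a conjecture about triangle-free induced subgraphs of graphs with large chromatic number'',
{\em J. Combinatorial Theory, Ser. B} {\bf 158} (2023), 63--69.

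\bibitem{long} M. Chudnovsky, A. Scott and P. Seymour, ``Induced subgraphs of graphs with large chromatic number. III. Long holes'',
{\em Combinatorica} {\bf 37} (2017), 1057--1072.

\bibitem{longodd} M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, ``Induced subgraphs of graphs with large chromatic number. VIII. Long odd holes'',
{\em J. Combinatorial Theory, Ser. B} {\bf 140} (2020), 84--97; arXiv:1701.07217.

\bibitem{erdos} P. Erd\H{o}s, ``Graph theory and probability'', {\em Canadian J. Math.} {\bf 11} (1959), 34--38.

\bibitem{gyarfas} A. Gy\'arf\'as, ``Problems from the world surrounding perfect graphs'', {\em Zastos. Mat.} {\bf 19} (1987), 413--441.

\bibitem{ko} D. K\"uhn and D. Osthus, ``Induced subdivisions in $K_{s,s}$-free graphs of large average degree'', {\em Combinatorica} {\bf 24} (2004), 287--304.

\bibitem{lm} H. Liu and R. Montgomery, ``A solution to Erd\H{o}s and Hajnal's odd cycle problem'', {\em J. Amer. Math. Soc.} {\bf 36} (2023), 1191--1234; arXiv:2010.15802.

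\bibitem{odd} A. Scott and P. Seymour, ``Induced subgraphs of graphs with large chromatic number. I. Odd holes'',
{\em J. Combinatorial Theory, Ser. B} {\bf 121} (2016), 68--84.

\bibitem{consec} A. Scott and P. Seymour, ``Induced subgraphs of graphs with large chromatic number. IV. Consecutive holes'',
{\em J. Combinatorial Theory, Ser. B} {\bf 132} (2018), 180--235; arXiv:1509.06563.

\bibitem{residue} A. Scott and P. Seymour, ``Induced subgraphs of graphs with large chromatic number. X. Holes of specific residue'',
{\em Combinatorica} {\bf 39} (2019), 1105--1132; arXiv:1705.04609.

\end{thebibliography}

\end{document}
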